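\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\Hu{{\mathcal H}}
\def\T{{\mathcal T}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}

\begin{document}
\title{On the homotopy groups of the Hurwitz spaces of branched coverings of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hurwitz space of meromorphic functions of degree $N$ with poles of prescribed orders is
compared with the moduli space of the underlying Riemann surfaces. The forgetful map is shown
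to be $(N-2)$-connected in every genus, and this range is exact whenever the genus is at least $N$.
For $N\geq4$ the fundamental group of the Hurwitz space is therefore a mapping class group. As an
application, every closed connected oriented smooth $n$-manifold is shown to be a branched
covering of the $n$-sphere whose degree depends only on $n$.
\end{abstract}

\section{Introduction}

A meromorphic function on a compact Riemann surface is determined, up to finitely many choices,
by its degree and its critical values. The spaces obtained by varying these values were shown
to be connected by Clebsch and Hurwitz, and this gave the first proof that the moduli space of
curves is connected. Much later Dubrovin \cite{Du} found that they carry Frobenius
structures, with the critical values as canonical coordinates. The associated
isomonodromic tau-function and $G$-function were computed in genus zero and one by Kokotov and
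Strachan \cite{KS}, and in higher genus by Kokotov and Korotkin \cite{KK}.

These functions are multivalued. In \cite{KS} their global behaviour is read off from an explicit
model of the Hurwitz space, in which the caustic and the Maxwell strata are included. In genus zero
the model is the complement of some hyperplanes. When the genus $g$ is large compared with the
degree $N$ there is in general no such model, and the surfaces that occur are very special: they
fill a subvariety of codimension $g+2-2N$ or more in the moduli space. The purpose of this paper is
to show that homotopy groups of low degree do not detect this.

Let $\Hu=\Hu_{g,N}(k_1,\dots,k_l)$ be the space of functions with poles of orders $k_1,\dots,k_l$,
and let $\M_{g,l}$ be the moduli space of surfaces with $l$ points and a non-zero tangent vector at
each. The latter is a classifying space for the mapping class group $\Gamma_{g,l}$ of a surface with $l$
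boundary circles. We prove that the forgetful map
\begin{equation}\label{theta}
\theta:\Hu_{g,N}(k_1,\dots,k_l)\longrightarrow\M_{g,l}
\end{equation}
is $(N-2)$-connected for all $g$ and all $k_s$. Thus, for $N\geq4$,
\[
\pi_1(\Hu)\cong\Gamma_{g,l}\,,\qquad \pi_i(\Hu)=0\quad(2\leq i\leq N-3)\,,
\]
and we show that $\pi_{N-2}(\Hu)\neq0$ if $g\geq N$.

A range that is independent of the genus has consequences in other dimensions.
Alexander \cite{Al} proved that every closed oriented triangulated $n$-manifold is a branched
covering of $S^n$, with a degree that grows with the triangulation. Degree $3$ suffices for $n=3$
\cite{Hi,Mo} and degree $4$ for $n=4$ \cite{Pi}, while the $n$-torus needs degree at least $n$
\cite{BE1}. For $n\geq5$ we know of no earlier bound that is independent of the manifold. We obtain
one for smooth manifolds, although it is much larger than the expected value $n$.

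The connectivity theorem is proved in section 2. In section 3 it is restated for surface bundles and
shown to be sharp. Branched coverings of $S^n$ are treated in section 4.

\section{The connectivity of the forgetful map}

The question of how highly connected the forgetful map is was raised by Bianchi \cite{Bi1}. He
deduced from the Riemann--Roch theorem that (\ref{theta}) is a homotopy equivalence for
$N\geq2g+l-1$. Segal's theorem on the meromorphic functions on a fixed surface \cite{Se} also
needs the degree to exceed twice the genus. In large genus the known homotopical results
concern $\pi_1$. Mapping classes can be realized by lifting braids when $N\geq3$ \cite{Hi,BE2}, and the
braids that lift trivially have been studied in degrees three and four \cite{BW,Pi,Ap}.
Another line of work fixes $N$ and lets $g$ grow. It has produced homological stability
\cite{EVW,LL,Ma}, the stable rational cohomology \cite{LL,Bi2} and a proof of the Picard rank conjecture
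\cite{We}. Those results concern homology with constant coefficients and do not determine homotopy groups.

Our proof cuts a covering along horizontal rays issuing from its critical points, as in the slit
models of Hilbert and B\"odigheimer (see \cite{Bi1}). Cutting simplifies the surface without changing
the degree, so the Riemann--Roch range is eventually reached. The possible cuts form a simplicial
complex, and the main step is to estimate its connectivity by a descending induction on $N$.

\subsection{Preliminaries}

A map is called $m$-connected if its homotopy fibres are $(m-1)$-connected. A space is
$(-1)$-connected if it is non-empty, and every space is $m$-connected for $m<-1$.

\subsubsection{Hurwitz spaces and decorated surfaces}

Let $k_1+\dots+k_l=N$. A point of $\Hu_{g,N}(k_1,\dots,k_l)$ is an isomorphism class of the following data:
\begin{itemize}
\item a compact connected Riemann surface $\L$ of genus $g$ and a meromorphic function $p$ on $\L$
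whose poles $\infty_1,\dots,\infty_l$ have orders $k_1,\dots,k_l$;
\item at each pole, a branch of the local parameter $\zeta_s=p^{-1/k_s}$.
\end{itemize}
No condition is imposed on the finite critical points. Counted with multiplicity, there are
$M=2g+l+N-2$ of them. The space is a complex manifold of dimension $M$: one obtains a chart by
replacing each critical germ $z^k+{\rm const}$ with $z^k+c_{k-2}z^{k-2}+\dots+c_0$. The map $\theta$ retains
$\L$, the poles and the vectors $\partial/\partial\zeta_s$.

A {\it decorated surface} of degree $N$ is a compact connected oriented surface $S$ with $N\geq 1$
disjoint closed intervals $I_1,\dots,I_N\subset\partial S$, at least one on each boundary circle, and
$r\geq0$ numbered interior marked points. On each interval the direction opposite to the boundary
orientation is called {\it upward}. If $S$ has genus $g$ and $l$ boundary circles, we put
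\[
e=e(S)=1-\chi(S)=2g+l-1\,,\qquad\mbox{so that}\quad M=N+e-1\,.
\]
Given $(\L,p)$ and $r$ distinct points of $\L$ other than the poles, take a large square $Q\subset\C$
with horizontal and vertical sides. Then $S_p=p^{-1}(Q)$ is a decorated surface, whose intervals are the
lifts of the left side of $Q$. A {\it marking} is an isotopy class of orientation-preserving
homeomorphisms $S\to S_p$ that take intervals to intervals and respect the marked points. The choice of $Q$ is
immaterial. Let $\T(S)$ be the space of marked coverings. It is a complex manifold of dimension $M+r$.

A choice of $\zeta_s$ is equivalent to a choice of interval on the $s$-th boundary circle. So for $r=0$
the space $\T(S)$ is the pull-back by $\theta$ of the Teichm\"uller space covering $\M_{g,l}$. That
space is contractible, and therefore {\it $\T(S)$ is the homotopy fibre of $\theta$}. Marked points are
allowed because they arise in the induction.

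The first lemma is Bianchi's theorem \cite{Bi1}, with marked points added.

\begin{lemma}\label{RR}
If $e(S)\leq N$ then $\T(S)$ is contractible.
\end{lemma}

\noindent{\bf Proof.} The divisor $D=\sum(k_s-1)\infty_s$ has degree $N-l\geq2g-1$, so
$H^1(\L,{\mathcal O}(D))=0$. Hence the functions with prescribed leading terms at the poles form an
affine space of dimension $N-l-g+1$. It follows that $\T(S)$ is an affine bundle over the
Teichm\"uller space of surfaces with $l$ tangent vectors and $r$ points. These surfaces have no
automorphisms unless $S$ is a disc and $r=0$. In that case $\T(S)$ is the affine space of monic
polynomials of degree $N$ whose roots have sum zero. $\square$

\subsubsection{Systems of arcs}

An {\it arc} is an embedded path in $S$ joining interior points of two different intervals, and
otherwise avoiding $\partial S$ and the marked points. During an isotopy its ends may slide along
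the intervals. For arcs $a,a'$ in a finite system $\sigma$ of disjoint arcs, write $a\to a'$ if some
interval contains an end of $a$ below an end of $a'$. The system is {\it acyclic} if this relation
has no directed cycle. It is {\it admissible} if it is acyclic and $S\setminus\sigma$ is connected.

Let $S|\sigma$ be the surface cut along $\sigma$. Its boundary contains two copies of each arc. Let
$\beta_i$ be the path that starts at the bottom of $I_i$ and follows the boundary of $S|\sigma$
until it first reaches the top of an interval. It consists alternately of upward segments of intervals and
copies of arcs.

\begin{lemma}\label{cut}
Let $\sigma$ be acyclic. The two copies of any $a\in\sigma$ lie on two different paths $\beta_{i(a)}$ and
$\beta_{j(a)}$. Every boundary circle of $S|\sigma$ contains one of the $\beta_i$. In particular
$S|\sigma$ has at most $N$ components, and no two arcs of $\sigma$ are isotopic.
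\end{lemma}

\noindent{\bf Proof.} Follow the boundary backwards from a copy of $a$. One descends an interval and
reaches either its bottom or a copy of an arc $a'$ with $a'\to a$. As there are no cycles, a bottom is
eventually reached, and no arc occurs twice on one path. A boundary circle without copies of arcs is a
boundary circle of $S$, so it too contains some $\beta_i$. Two isotopic arcs would enclose a
rectangle containing no $\beta_i$. $\square$

\medskip

For admissible $\sigma$ we decorate $S|\sigma$ with the initial segments of the $\beta_i$, that is,
the parts of the $I_i$ below all ends of arcs. This decorated surface has the same degree $N$, and
\[
e(S|\sigma)=e(S)-|\sigma|\,.
\]
Let $\D(S)$ be the simplicial complex whose simplices are the isotopy classes of non-empty admissible
systems. For $N=2$ it is the disordered arc complex of Harr, Vistrup and Wahl \cite{HVW}. We use the
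standard facts about isotopy on surfaces \cite{FM}. An admissible system is determined up to ambient
isotopy by the classes of its members. Moreover, for homeomorphisms that agree on $\sigma$, and for arcs that extend $\sigma$
to an admissible system, isotopy in $S$ is equivalent to isotopy in $S|\sigma$.

\subsubsection{A fibre lemma}

The following is a simple form of Quillen's fibre lemma.

\begin{lemma}\label{fib}
Let $X$ be a subcomplex of a product $Y\times Y'$ of regular cell complexes. Suppose that, for every $c$,
the fibre of $X\to Y$ over each open $c$-cell is $(m-c-1)$-connected. Then $X\to Y$ is $m$-connected.
\end{lemma}

\noindent{\bf Proof.} Let $F$ be the fibre over a cell $D^c$ and $CF$ the cone on it. The fibres over the
faces of $D^c$ contain $F$. So the mapping cylinder is built from $X$, in order of increasing $c$, by attaching
the contractible spaces $D^c\times CF$ along $D^c\times F\cup\partial D^c\times CF$. The latter is
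the join $S^{c-1}*F$, which is $(m-1)$-connected. $\square$

\subsection{Calculation of the connectivity}

\subsubsection{Free critical points}

Let $p\in\T(S)$ and let $P$ be a simple critical point. The horizontal ray running to the left from
$p(P)$ has two lifts starting at $P$. Call $P$ {\it free} if they contain no other critical point
and no marked point. The two lifts then form an arc in $S_p$. Its ends lie on different intervals,
because an interval has only one point at each height $\Im p$.

The arcs of different free points are disjoint. They form an acyclic system, since the height
increases strictly along $\to$. Let $\D_p\subset\D(S)$ be the finite complex of its admissible subsystems, and put
\[
U_\sigma=\{p\in\T(S):\sigma\in\D_p\}\,.
\]
Freeness is an open condition, so $U_\sigma$ is open.

\begin{lemma}\label{slit}
For every simplex $\sigma$ of $\D(S)$, the space $U_\sigma$ is homotopy equivalent to $\T(S|\sigma)$.
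\end{lemma}

\noindent{\bf Proof.} For $p'\in\T(S|\sigma)$ the marking numbers the $N$ sheets over a half-plane
$\Re\lambda\ll0$. Let $\Omega\subset\T(S|\sigma)\times\C^\sigma$ consist of the $(p',(\lambda_a))$ such that
\begin{itemize}
\item $\Im\lambda_a<\Im\lambda_{a'}$ whenever $a\to a'$;
\item the ray $\lambda_a-\R_{\geq0}$, lifted from its far end in the sheets $i(a)$ and $j(a)$,
meets no critical point and no marked point.
\end{itemize}
These $2|\sigma|$ lifts are disjoint, since any two start in different sheets or at different heights.
Slit $S_{p'}$ along them. In the $i$-th sheet the slits occur, from the bottom upwards, in the same order
as the copies of arcs on $\beta_i$. The marking therefore identifies the slit surface with $S|\sigma$,
and the two banks of each slit together make up one copy of an arc. For each $a$, glue its two slits
crosswise. The result is a covering $p$ marked by $S$, with a free point over $\lambda_a$ whose arc is $a$.

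Conversely, given $p\in U_\sigma$, cut along the arcs of $\sigma$ and fold each copy at the
critical point, identifying points with equal values of $p$. This gives a point of $\Omega$. The two
constructions are continuous and mutually inverse, so $U_\sigma\cong\Omega$.

Choose a continuous function $\mu(p')$ smaller than the real parts of all critical values and of the
values at the marked points. Moving the $\lambda_a$ to the left preserves $\Omega$, and so $\Omega$ retracts by
deformation onto the set where $\Re\lambda_a\leq\mu(p')$ for all $a$. There the second condition is automatic.
The first defines a convex set of imaginary parts, which is non-empty because $\sigma$ is acyclic. Hence
$\Omega\simeq\T(S|\sigma)$. $\square$

\medskip

Attach to $p\in\T(S)$ the $M+r$ numbers given by its critical values, with multiplicity, and its values
at the marked points. This defines a holomorphic map $\T(S)\to{\rm Sym}^M\C\times\C^r$ with discrete
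fibres. Stratify $\T(S)$ by the equalities and inequalities among the real parts, and among the imaginary
parts, of these numbers. Along a path in a stratum the covering changes by an isotopy of $\C$ that takes
horizontal lines to horizontal lines, so $\D_p$ is constant. Fix a subanalytic triangulation of $\T(S)$
compatible with the strata. It is a combinatorial manifold \cite{SY}. For an open simplex $\tau$ write
$\D_\tau$ for the common value of $\D_p$, $p\in\tau$.

\begin{lemma}\label{rank}
If $\tau$ has real codimension $c$ then $\D_\tau$ is $(e-c-2)$-connected.
\end{lemma}

\noindent{\bf Proof.} Suppose that on $\tau$ the $M+r$ numbers take $s$ distinct values, lying on $h$
horizontal lines. Then $\dim\tau\leq s+h$, so $c\geq2(M+r)-s-h$. Consider the leftmost value on each line.
At most $M+r-s$ of these values are repeated, and at most $r$ belong to marked points. Each of the others is the
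value at a free point. So the number of free points is at least
\[
h-(M+r-s)-r\geq M-c\,.
\]
Cut $S$ along all their arcs, and form the graph with a vertex for each piece and an edge for each arc.
It is connected and, by Lemma \ref{cut}, has at most $N$ vertices. Its first Betti number is therefore at least
$M-c-N+1=e-c$. A set of edges is a simplex of $\D_\tau$ exactly when its removal leaves the graph
connected. Thus $\D_\tau$ is the independence complex of a cographic matroid of rank at least $e-c$.
The independence complex of a matroid of rank $\rho$ is $(\rho-2)$-connected \cite{Bj}. $\square$

\medskip

Let $\tau^*$ be the closed cell dual to $\tau$; its dimension is the codimension of $\tau$. Put
\[
X(S)=\bigcup_\tau\tau^*\times\D_\tau\subset\T(S)\times\D(S)\,.
\]
Since the $U_\sigma$ are open, $\D_\tau\subset\D_{\tau'}$ whenever $\tau$ is a face of $\tau'$. So the fibre
of $X(S)$ over the interior of $\tau^*$ is $\D_\tau$. The fibre over the interior of a simplex $\sigma$ of $\D(S)$
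is the union of the $\tau^*$ with $\tau\subset U_\sigma$. This union is a deformation retract of $U_\sigma$, because the
complement of $U_\sigma$ is a subcomplex. Lemmas \ref{fib}, \ref{slit} and \ref{rank} now give:
\begin{itemize}
\item[(A)] the projection $X(S)\to\T(S)$ is $(e-1)$-connected;
\item[(B)] if $\T(S|\sigma)$ is $q$-connected for every simplex $\sigma$, then $X(S)\to\D(S)$ is $(q+1)$-connected.
\end{itemize}

\subsubsection{The Main Theorem}

\begin{theorem}\label{main}
For every decorated surface $S$ of degree $N$ the space $\T(S)$ is $(N-3)$-connected. In particular,
the map $\theta:\Hu_{g,N}(k_1,\dots,k_l)\to\M_{g,l}$ is $(N-2)$-connected for every genus $g$ and all
orders $k_1,\dots,k_l$.
\end{theorem}

Let $\hat\Hu$ be the covering of $\Hu$ given by a choice of canonical basis of cycles on $\L$. This is the space
on which Dubrovin's construction is carried out. Let $\Hu^0\subset\Hu$ be the open set where the
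$M$ critical values are distinct. It is a finite covering of a configuration space, and
$\pi_1(\Hu^0)$ is the group of braids that lift to $\L$.

\begin{corollary}
Let $N\geq4$.
\begin{itemize}
\item[\rm(i)] $\pi_1(\Hu)\cong\Gamma_{g,l}$, and $\pi_i(\Hu)=0$ for $2\leq i\leq N-3$.
\item[\rm(ii)] For every $\Gamma_{g,l}$-module $V$, the map $H_i(\Hu;V)\to H_i(\Gamma_{g,l};V)$ is bijective for
$i\leq N-3$ and surjective for $i=N-2$.
\item[\rm(iii)] The space $\hat\Hu$ is connected. Its fundamental group is the Torelli group, that is, the kernel of
$\Gamma_{g,l}\to{\rm Sp}(2g,\Z)$, and it has the homology of this group in degrees at most $N-3$.
\item[\rm(iv)] The kernel of the lifting homomorphism $\pi_1(\Hu^0)\to\Gamma_{g,l}$ is normally generated by small loops
around the caustic and the Maxwell strata.
\end{itemize}
\end{corollary}

\noindent The first three statements are immediate from the theorem. The fourth follows from the first, because $\Hu^0$
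is the complement of these hypersurfaces in the manifold $\Hu$.

\subsubsection{Proof of the main theorem}

The proof of the next proposition is a link argument of the kind described in \cite{HV}.

\begin{proposition}\label{arcs}
The complex $\D(S)$ is $\min(e-2,\,N-3)$-connected.
\end{proposition}

\noindent{\bf Proof.} We use induction on $e-N$. If $e\leq N$ then $\T(S)$ and all the $\T(S|\sigma)$ are
contractible by Lemma \ref{RR}. By (A) the space $X(S)$ is $(e-2)$-connected, and by (B) it is weakly
equivalent to $\D(S)$.

Now let $e\geq N+1$. Add one more interval $I_*$ to the boundary of $S$, obtaining a decorated surface
$S^+$ of degree $N+1$ with the same $e$. By induction $\D(S^+)$ is $(N-2)$-connected. Its simplices
with no end on $I_*$ form the subcomplex $\D(S)$. It is enough to show that the inclusion
$\D(S)\subset\D(S^+)$ is $(N-2)$-connected.

For a simplex $\rho$ of $\D(S^+)$, let $\rho_*$ be the set of arcs of $\rho$ that end on $I_*$, or that
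can be reached from such an arc by a directed path in $\rho$. This set increases with $\rho$, and
$(\rho_*)_*=\rho_*$. It is empty exactly when $\rho$ lies in $\D(S)$. For a simplex $\sigma$ with
$\sigma_*=\sigma$, let $G_\sigma$ be the complex of all $\rho$ in the link of $\sigma$ such that
$(\sigma\cup\rho)_*=\sigma$. Then $\D(S^+)$ is obtained from $\D(S)$ by attaching the contractible
complexes $\sigma*G_\sigma$ along $\partial\sigma*G_\sigma$, in order of increasing $k=|\sigma|$.
We must show that $\partial\sigma*G_\sigma$ is $(N-3)$-connected. Since $\partial\sigma=S^{k-2}$, it
suffices to prove that $G_\sigma$ is $(N-2-k)$-connected.

The condition $(\sigma\cup\rho)_*=\sigma$ says that $\rho$ has no end on $I_*$, and that on every
other interval its ends lie below those of $\sigma$. So $\rho$ is a system of arcs on $S^+|\sigma$ ending
on the first $N$ intervals. For such a system no arrow leads from $\sigma$ to $\rho$. Hence
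$\sigma\cup\rho$ is admissible in $S^+$ if and only if $\rho$ is admissible in $S^+|\sigma$.

Delete the last interval from $S^+|\sigma$. If this leaves a boundary circle with no interval, fill that
circle with a disc containing a new marked point. The result is a decorated surface $S_\sigma$ of degree $N$ with
\[
G_\sigma\cong\D(S_\sigma)\,,\qquad e-k-1\leq e(S_\sigma)\leq e-k\,.
\]
The induction hypothesis applies to $S_\sigma$, so $G_\sigma$ is $\min(e-k-3,\,N-3)$-connected. As
$e\geq N+1$ and $k\geq1$, this number is at least $N-2-k$. $\square$

\medskip

Theorem \ref{main} now follows by induction on $e$, with $N$ fixed. For $e\leq N$ it is contained in Lemma
\ref{RR}. Let $e\geq N+1$. Every $\T(S|\sigma)$ is $(N-3)$-connected by induction, and so is $\D(S)$ by
Proposition \ref{arcs}. By (B) the same holds for $X(S)$, and by (A) it holds for $\T(S)$. $\square$

\section{Surface bundles as branched coverings}

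Consider an oriented bundle of compact connected surfaces over a CW complex $B$, with its boundary
identified with $l\geq1$ copies of $B\times S^1$. It is classified by a map $B\to\M_{g,l}$. A lift of
this map to $\Hu$, up to homotopy, presents the bundle as a fibrewise branched covering of
$B\times D^2$. By Theorem \ref{main} and obstruction theory, such a presentation exists for any
$k_1+\dots+k_l=N$ as soon as
\[
N\geq\dim B+2\,,
\]
and the lift is unique up to homotopy if the inequality is strict. We now show that the bound cannot be lowered.

\begin{theorem}\label{sharp}
If $g\geq N\geq2$ then $\theta$ is not $(N-1)$-connected, whatever the orders $k_s$. In particular
$\pi_{N-2}(\Hu_{g,N}(k_1,\dots,k_l))\neq0$ for $g\geq N\geq4$.
\end{theorem}

The obstruction below is a version of the cup-length bound of Berstein and Edmonds \cite{BE1}; compare also
\cite{CvG}. The bundles on which it is evaluated are abelian cycles of the type used by Church and Farb \cite{CF}.

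\medskip

\noindent{\bf Proof.} Let $B$ be the torus of dimension $N-1$. A map $B\to\M_{g,l}$ gives a bundle $E\to B$
of closed surfaces with $l$ sections $\infty_s$, and $\dim E=N+1$. Cohomology is taken with rational coefficients.

Suppose that the map lifts to $\Hu$. We claim that
\begin{equation}\label{cup}
\xi_1\cdots\xi_{N+1}=0\quad\mbox{for all $\xi_j\in H^1(E)$ that vanish on every section $\infty_s$.}
\end{equation}
The lift gives a map $E\to B\times{\mathbb P}^1$ of degree $N$. Its fibres, counted with multiplicity, define
a continuous map $B\times{\mathbb P}^1\to{\rm Sym}^NE$. For $\xi\in H^*(E)$ let $\tr\xi$ be the pull-back of
$\sum_i{\rm pr}_i^*\xi\in H^*(E^N)^{S_N}=H^*({\rm Sym}^NE)$. On classes pulled back from
$B\times{\mathbb P}^1$ this operation is multiplication by $N$, so it is injective in the top degree. If $\xi$ vanishes on
the sections $\infty_s$ then $\tr\xi$ vanishes on $B\times\{\infty\}$. It is then a multiple of the
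generator of $H^2({\mathbb P}^1)$, and so the product of two such traces is zero.

The sum of ${\rm pr}_{i_1}^*\xi_1\cdots{\rm pr}_{i_{N+1}}^*\xi_{N+1}$ over distinct indices in
$\{1,\dots,N\}$ is empty. Expanding it by inclusion and exclusion, we find that
$N!\,\tr(\xi_1\cdots\xi_{N+1})$ is a combination of products of two or more traces of subproducts. Hence it vanishes, which proves (\ref{cup}).

It remains to construct a bundle that violates (\ref{cup}). Since $g\geq N$, the closed surface is a chain of
connected subsurfaces $F_0,\dots,F_{N-1}$, where $F_{j-1}$ meets $F_j$ in two curves $\gamma_j,\gamma_j'$,
the piece $F_0$ has genus one, and $F_{N-1}$ contains the points $\infty_s$. The $\gamma_j$ are
independent in homology. Let $f_j$ be the product of a positive Dehn twist about $\gamma_j$ and a
negative one about $\gamma_j'$. The $f_j$ have disjoint supports and act trivially on homology. Let
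$E\to B$ be the bundle with these monodromies. Each point $x$ outside the supports defines a section $s_x$.

For $j\leq N-1$ choose $\xi_j\in H^1(E)$ with $\xi_j(\gamma_i)=\delta_{ij}$ that vanishes on $\infty_1$.
This is possible because the bundle has a section and trivial action on homology. The sections
$\infty_s$ are homotopic, so $\xi_j$ vanishes on all of them. Let $x\in F_0$. A path from $\infty_1$ to $x$ is
changed by $f_i$ by the cycle $\pm\gamma_i$. So the $i$-th coordinate circles of the sections $s_x$ and
$\infty_1$ differ by $\pm\gamma_i$ in $H_1(E)$. It follows that $s_x^*\xi_1,\dots,s_x^*\xi_{N-1}$ is a basis of
$H^1(B)$.

Finally, collapse the complement of a one-holed torus in $F_0$. This gives a map from $E$ to a
two-dimensional torus which is constant on the $\infty_s$. Let $\xi_N,\xi_{N+1}$ be the pull-backs of its
two generators. Their product is Poincar\'e dual to $\pm s_x$, and therefore $\xi_1\cdots\xi_{N+1}\neq0$. This bundle
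does not lift to $\Hu$, as it would if $\theta$ were $(N-1)$-connected. $\square$

\section{Manifolds as branched coverings of the sphere}

As in \cite{BE1}, a {\it branched covering} of closed manifolds is a continuous, open, finite-to-one map.

\begin{theorem}\label{alex}
For every $n\geq4$ there is a number $c(n)$ with the following property. Every closed connected oriented smooth
$n$-manifold admits a branched covering onto $S^n$ of degree $N$, for each $N\geq c(n)$.
\end{theorem}

We first present the manifold as a family of surfaces with a bounded amount of singularity in each fibre. We then
choose a function of degree $N$ on every fibre, keeping a given function near the singular points. This calls
for a relative form of Theorem \ref{main}.

\subsection{Coverings with prescribed germs}

Let $S$ be a decorated surface with further interior points $z_1,\dots,z_m$, divided into groups. Give each
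$z_i$ an order $\kappa_i\geq1$ and a tangent direction, and put $K=\sum\kappa_i$. Let $\T'(S)$ be the space of
marked coverings $p$ such that
\begin{itemize}
\item $p$ has local degree exactly $\kappa_i$ at $z_i$, and takes a single value on each group;
\item the given direction at $z_i$ is one of the $\kappa_i$ directions in which $p-p(z_i)$ is real and positive.
\end{itemize}
Markings and their isotopies are now required to preserve the directions.

\begin{proposition}\label{germs}
The space $\T'(S)$ is $(N-3-2K)$-connected.
\end{proposition}

\noindent{\bf Proof.} Suppose first that $e+K+m\leq N$. With $D$ as in Lemma \ref{RR}, the divisor
$D-\sum(\kappa_i+1)z_i$ has degree at least $2g-1$. So the leading terms at the poles and the
$\kappa_i$-jets at the $z_i$ can be prescribed independently. We require the jets to be $w_j+x_i^{\kappa_i}$, where
$w_j$ is an arbitrary value for the group of $z_i$, and $x_i$ is a local parameter normalized by a tangent
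vector at $z_i$. This makes $\T'(S)$ an affine bundle over a Teichm\"uller space, so it is contractible.

Otherwise $e\geq N+1-K-m$, and we use induction on $e$. Arcs, and the rays from free points, must now also
avoid the $z_i$. The complex $\D(S)$ is the one obtained by regarding the $z_i$ as marked points, so
Proposition \ref{arcs} applies to it. Lemma \ref{slit} and statement (B) hold with the same proofs.

In Lemma \ref{rank}, replace $M$ by the number $M-K+m$ of critical points other than the $z_i$, and count the
value of each group as the value at one marked point. The complex dimension of the manifold $\T'(S)$ is again
the total number of these values. The proof then shows that $X(S)\to\T'(S)$ is
$(e-K+m-1)$-connected. Now $e-K+m-1\geq N-2K$, and $e-2\geq N-1-2K$ because $m\leq K$. The induction
therefore closes as in Theorem \ref{main}. $\square$

\medskip

We restate this for maps on a fixed surface. Let $P$ be a compact connected oriented surface with one
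{\it outer} boundary circle, parametrized by $\vartheta\in S^1\subset\C$, and some {\it inner} circles, divided into
groups. Suppose given a covering map $u$ from the circles of the $j$-th group to the boundary of a round disc
$\Delta_j\subset\C$. Cap each inner circle by a disc and extend $u$ over it radially; we assume that the
extension preserves orientation. Let $K$ be the total degree of $u$, and let $D^2\subset\C$ be the closed unit disc.

Let $\E(P)$ be the set of orientation-preserving branched coverings $p$ from the capped surface to $D^2$ that are
unbranched along $\partial P$ and satisfy
\[
p=\vartheta^N\ \mbox{on the outer circle},\qquad p=w_j+\rho_ju\ \mbox{on the caps of the $j$-th group},
\]
for some $w_j\in\C$ and $\rho_j>0$. Pulling back the complex structure gives a point of $\T'(S)$, where $S$ is the capped surface
and the $z_i$ are the centres of the caps. Together with the $\rho_j$, this point determines $p$ up to
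a homeomorphism of $P$ isotopic to the identity relative to $\partial P$. We topologize $\E(P)$ as the resulting
principal bundle.

The structure group of this bundle is weakly contractible \cite{Ha}. Its base is the open set of pairs
$(p,(\rho_j))$ for which the caps are disjoint and contain no further critical points, and for which the critical values and the
images of the caps lie inside $D^2$. These conditions are preserved by decreasing the $\rho_j$, and by multiplying $p$
and the $\rho_j$ by a common factor in $(0,1]$. On any compact family in $\T'(S)$ they can be achieved in this
way. So the base is weakly equivalent to $\T'(S)$, and
\begin{equation}\label{E}
\E(P)\ \mbox{is $(N-3-2K)$-connected.}
\end{equation}

\subsection{A family of singular surfaces}

Let $Y$ be a manifold as in Theorem \ref{alex}. Put $T=S^{n-2}$, so that $S^n=T\times D^2\cup D^{n-1}\times S^1$.

\begin{lemma}\label{book}
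There is a number $K=K(n)$ for which the following holds. One can write $Y=W\cup(D^{n-1}\times S^1)$ with
$\partial W=T\times S^1$, and find an open finite-to-one map $f=(\pi,u):W\to T\times D^2$ and a compact set
$Z$ in the interior of $W$, such that:
\begin{itemize}
\item[\rm(i)] $f$ is unbranched near $\partial W$, and $f(t,\vartheta)=(t,\vartheta^{N'})$ on $\partial W$ for some $N'$;
\item[\rm(ii)] near a point outside $Z$, the map $f$ is either a homeomorphism or a cyclic covering branched along the
graph of a smooth function of $t$;
\item[\rm(iii)] each fibre $W_t=\pi^{-1}(t)$ contains finitely many critical points of $f$, and the local degrees of $f$ at the
points of $Z\cap W_t$ have sum at most $K$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.} A closed smooth $n$-manifold has a triangulation in which the number of simplices at a
vertex is bounded in terms of $n$ alone. One may take the Delaunay triangulation of a sufficiently fine, suitably perturbed
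net \cite{BDG}. We apply Alexander's construction to its barycentric subdivision, whose vertices are labelled
$0,\dots,n$. Regard $S^n$ as the double of a simplex, and map each $n$-simplex according to its labels onto the half for
which orientation is preserved. This is a piecewise linear branched covering. Its local degrees are
at most some $L=L(n)\geq2$.

The degree can be raised by one as follows. Choose a small $(n-1)$-disc off the branch set, cut $Y$ along one of its lifts and a
new copy of $S^n$ along the disc itself, and glue crosswise. This changes neither $Y$ nor the bound $L$. So we may assume that
the degree $N'$ is prime. The monodromy group is transitive and therefore contains an $N'$-cycle. Represent
this by an embedded loop off the branch set. The loop is unknotted, since $n\geq4$ \cite{Ze}.

Identify $S^n$ with the boundary of a cube in $\R^{n-1}\times\C$ so that the loop becomes its intersection
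with $0\times\C$. After subdivision the covering is a simplexwise linear map
$\phi=(\phi',\phi''):Y\to(\R^{n-1}\times\C)\setminus0$. The vertices of each oriented $n$-simplex go to a positive
basis. Perturb the images of the vertices slightly. The map $\phi/|\phi|$ is still a branched covering. Its local degree
along an open simplex is the degree of a map defined on the link, and so is unchanged. In particular the critical
subcomplex is unchanged, and $\phi'$ does not vanish on it. Put
\[
\pi=\phi'/|\phi'|\,,\qquad u=\varepsilon\,\phi''/|\phi'|\,,\qquad W=\{\varepsilon|\phi''|\leq|\phi'|\}\,.
\]
For small $\varepsilon$ the closure of $Y\setminus W$ is a connected unbranched covering of $D^{n-1}\times S^1$. This gives (i).

Let $Z$ be the $(n-3)$-skeleton of the critical subcomplex. For a generic perturbation the vectors $\phi'(v)$ at any $n-1$
vertices are independent. Then $\pi$ is injective on each critical simplex, and (ii) holds. Now suppose that
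an open simplex of $Z$ meets $W_t$. For each of its vertices $v$, the vector $\phi'(v)$ lies in the proper subspace of $\R^{n-1}$
spanned by $t$ and the images of the other vertices. So a sequence of $n-1$ such simplices, each having a vertex
not used by the earlier ones, imposes at least $n-1$ independent conditions. As $\dim T=n-2$, for a generic perturbation no
fibre admits such a sequence. The simplices of $Z$ whose interiors meet $W_t$ therefore involve at most
$(n-2)^2$ vertices in all. This proves (iii) with $K=2^{(n-2)^2}L$. $\square$

\subsection{Reduction of the degree}

We now prove Theorem \ref{alex} with $c(n)=n+2K$. Let $N\geq c(n)$.

Fix $t_0\in T$. Off finitely many values, $u:W_{t_0}\to D^2$ is a covering, and it is connected by (i).
Since $f$ is open, the total space of this covering is dense in $W_{t_0}$. Hence $W_{t_0}\setminus Z$ is a connected
surface, and near a point $z\in Z$ the fibre is a union of discs with common centre $z$.

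For each $z\in Z\cap W_{t_0}$ choose a small closed disc $\Delta$ about $u(z)$, and then choose a much smaller closed ball $O$ about $t_0$.
Call the component of $f^{-1}(O\times\Delta)$ containing $z$ a {\it box} over $O$. The boxes are
disjoint and unbranched over $O\times\partial\Delta$, and their total degree is at most $K$. Their fibrewise interiors contain
$Z\cap\pi^{-1}(O)$. They can be made as small as we wish.

Remove these interiors from $\pi^{-1}(O)$. By (ii), what remains has a smooth structure in which $\pi$ is a proper submersion,
with charts $(t,(u-w(t))^{1/k})$. It is therefore a product $O\times P$, with $P$ a compact connected surface. The product
structure may be chosen so that $\vartheta$ on the outer circle, and $u$ on the inner circles, do not depend on $t$. We put two inner
circles in the same group when they bound the same box. By (\ref{E}), the space $\E(P)$ is $(n-3)$-connected.

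Choose successively finite families ${\mathcal O}_0,\dots,{\mathcal O}_{n-2}$ of such balls, with their boxes, so
that the interiors of the balls in each family cover $T$. We can arrange that
\begin{itemize}
\item[$(*)$] if $O\in{\mathcal O}_i$, $O'\in{\mathcal O}_j$ and $i<j$, then over $O\cap O'$ each box of $O'$
lies in the fibrewise interior of a single box of $O$.
\end{itemize}
Indeed, when choosing a ball about $t_0$, take it disjoint from the earlier balls that do not contain $t_0$. For each of the
other earlier balls, take the new box at $z$ inside the earlier box containing $z$. Now triangulate $T$ so finely that every simplex
lies in a member of each family. To an $i$-simplex $A$ assign a ball of ${\mathcal O}_i$ containing it, together with the
corresponding boxes and surface $P_A$.

We construct a continuous function $p:W\to D^2$ by induction over the skeleta of $T$. Over each simplex $A$ it is to
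be given on $A\times P_A$ by a continuous map $A\to\E(P_A)$, and on the $j$-th box by the
corresponding expression $w_j(t)+\rho_j(t)u$.

Suppose this has been done over $\partial A$, and let $A'$ be a proper face of $A$. By $(*)$, over $A'$ the function $p$ has the required
form on the boxes of $A$. On the fibres of $A'\times P_A$ it is obtained by gluing the given
coverings on $P_{A'}$ to affine functions of $u$ on the regions between the two systems of boxes. These regions avoid
$Z$, so by (ii) the branch data on them vary continuously. Thus $p$ defines a continuous map
$\partial A\to\E(P_A)$. Since $\dim A\leq n-2$, it extends over $A$. This completes the induction.

Define $F:Y\to S^n$ to be $(\pi,p)$ on $W$ and $(y,\vartheta)\mapsto(y,\vartheta^N)$ on $D^{n-1}\times S^1$.
It is continuous, finite-to-one and of degree $N$. Near a point of $Z$ it is $f$ followed by a homeomorphism
$(t,u)\mapsto(t,w(t)+\rho(t)u)$, so it is open there. Near any other point of $W$ it is a continuous family of
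branched coverings of a surface. These have positive local degree, and so $F$ is open there as well. On the rest of $Y$ it is a local
homeomorphism. $\square$

\section{Comments}

The genus zero $G$-function of \cite{KS} is a linear combination of logarithms of invertible regular functions on the Hurwitz
space. No non-trivial formula of this kind exists for $g\geq3$ and $N\geq4$. In that range
$\pi_1(\Hu)=\Gamma_{g,l}$ is perfect \cite{FM}, and so every invertible regular function on $\Hu$ is constant. More generally, for
$N\geq4$ any multivalued function that continues analytically along all paths in $\Hu$ becomes single-valued once the surface $\L$
is marked. Its monodromy is a representation of the mapping class group, however small $N$ is compared with $g$.

Two problems remain open. The first is to compute $\pi_{N-2}(\Hu)$ as a $\Gamma_{g,l}$-module; Theorem \ref{sharp}
shows only that it is non-zero for $g\geq N\geq4$. The second is to decide whether one may take $c(n)=n$ in Theorem
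\ref{alex}, and whether the covering may be taken piecewise linear. Neither is proved here. For a family of non-singular surfaces over
$S^{n-2}$, Theorem \ref{main} gives exactly the degree $n$. The excess $2K$ is due entirely to the singular fibres.

\end{document}
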